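# An efficient approximation scheme for the Dynamic Storage Allocation problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Dynamic Storage Allocation, axis-parallel rectangles may slide vertically but not horizontally, and all of them must be placed without overlap in a strip of least possible height. The problem is strongly NP-hard. Since the work of Buchsbaum et al. [STOC'03], the best known approximation ratio has been $2+\varepsilon$.

We give a deterministic $(1+\varepsilon)$-approximation that runs in time $f(\varepsilon)$ times a fixed polynomial in the input size, with no assumption on the rectangles. The proof adapts an idea that Mari, Picavet and Pilipczuk introduced for 2D Knapsack: once a cheap separator is removed, a packing splits into parts that are either light or can be rounded. We combine it with a density argument, a form of linear grouping, and dynamic programming.

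## 1 Introduction

We consider the classic offline model of memory allocation, known as Dynamic Storage Allocation (DSA). The input is a set of *items*. Each has a *height*, the amount of contiguous memory it needs, and a *lifetime*, the time interval during which it needs it. Every item must be given a fixed address so that items alive at the same time use disjoint memory. The goal is to minimize the size of the memory, and we write $\mathrm{OPT}$ for the minimum. A basic lower bound is the *load* $L$, the largest total height of items alive at one time.

DSA is Problem SR2 of Garey and Johnson [5]. Stockmeyer proved it NP-hard even for heights in $\{1,2\}$; his proof is reproduced in [2]. Kierstead obtained approximation ratios of $80$ [11] and $6$ [12], and Gergov improved these to $5$ [6] and $3$ [7]. In 2003, Buchsbaum, Karloff, Kenyon, Reingold and Thorup [3] reached $2+\varepsilon$ and gave approximation schemes for special cases. Later papers list $2+\varepsilon$ as the best known ratio [10, 14]. To our knowledge, it has remained open whether DSA has a PTAS, or even an approximation ratio below $2$.

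Neighbouring problems have seen more progress. Kar, Khan and Wiese [10] studied packing the items into few memories of a given size, and Hwang [9] recently gave an efficient approximation scheme for vector scheduling with time intervals. Closest to us is the work of Mömke and Wiese [14] on selecting a most profitable subset of the items. With slightly enlarged memory, they obtain ratio $3/2+\varepsilon$ in polynomial time and $1+\varepsilon$ in quasi-polynomial time. They discard items of small total profit, but such items may have large load, so their results do not give a scheme for DSA.

**Our contribution.** We show that DSA has an efficient polynomial-time approximation scheme; Theorem 1 gives the formal statement. By strong NP-hardness, there is no fully polynomial scheme unless $\mathsf P=\mathsf{NP}$.

To explain the difficulty, we recall where the factor $2$ comes from.

- *Small items.* If all heights are much smaller than $L$, then memory $(1+\varepsilon)L$ suffices. This is the main theorem of [3], proved by grouping items into boxes.
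- *Large items.* If all heights are $\Omega(L)$, then boundedly many items are alive at any time, and dynamic programming applies.

Stacking the two solutions loses a factor of $2$. To interleave them, one would like a wide gap between the large and the small heights. Such a gap is usually created by removing the cheapest of many classes of medium items. This fails for DSA, because load is a maximum over time: every class may have load $L$, each at a different moment.

We start instead from the structural lemma of Mari, Picavet and Pilipczuk [13]. They divide a packing of wide rectangles into regions that are *light* (they hold few items) or *roundable* (their items still fit after the widths are rounded up). Their key observation is that if all left-to-right chains of items in a region are long, then a small separator cuts them, and removing it makes rounding possible.

Our structural lemma (Lemma 10) carries this idea over to DSA. We divide an allocation into thin horizontal bands. In each band we follow chains of small items outward from a few given moments. A chain either stops early or runs through many disjoint layers, any of which can serve as a separator. After removing a set of small load, we are left with two kinds of items.

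- *Rigid items* keep their positions. Only boundedly many are alive at the given moments, so they form the light part.
- *Contained items* lie in rectangular containers much taller than themselves. Only the load matters inside a container, so lifetimes can be rounded there.

The separator has to be cheap at every moment, and for this reason different bands choose their layers independently. A density argument replaces the missing gap between heights.

One obstacle remains. The structural lemma applies only at a time scale on which the small items are short-lived, and an instance may have unboundedly many nested time scales. We process them in $O(1/\varepsilon)$ rounds. Each round moves a few long-lived items into reserved memory, and the space they vacate becomes the reserve of the next round. Thus the reserve is paid for only once.

Several ingredients are borrowed. Besides the idea from [13], we use the boxing technique and the theorem on small items from [3]. Solutions made of boundedly overlapping boxes appear in [14]. Cutting at one of many layers is the shifting technique [1, 8], which for us takes the place of Menger's theorem in [13]. The handling of the reserve is inspired by linear grouping [4] and by the way free space is passed down a recursion in [3].

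## 2 Preliminaries

**Basic terminology.** We write $[k]=\{1,\dots,k\}$. A *unit fraction* is the reciprocal of a positive integer.

An *item* $x$ has a height $h(x)>0$ and a lifetime $I(x)$, which is a nonempty bounded open interval. It is *alive* at $t$ if $t\in I(x)$. For a finite set $X$ of items, $h(X)$ is its total height, $L_t(X)$ is the total height of its items alive at $t$, and $L(X)=\max_t L_t(X)$ is its *load*.

An *allocation* of $X$ is a map $y\colon X\to\mathbb R_{\ge0}$ such that the open rectangles $I(x)\times(y(x),y(x)+h(x))$ are pairwise disjoint. The second factor is the *vertical range* of $x$. When an allocation is fixed, we identify items with their rectangles. The *height* of the allocation is $\max_x(y(x)+h(x))$, and $\mathrm{OPT}(X)$ is the least possible height. Clearly $L(X)\le \mathrm{OPT}(X)$.

**The problem and the main result.** An instance of DSA is a set of items with rational data encoded in binary. Half-open lifetimes would give the same problem. If the heights are integers, then rounding all addresses down preserves feasibility, so we need not require integral addresses.

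> **Theorem 1.** There is a deterministic algorithm that, given $\varepsilon\in(0,1]$ and an instance $X$ of DSA of encoding length $\|X\|$, returns an allocation of height at most $(1+\varepsilon)\mathrm{OPT}(X)$. It runs in time $f(\varepsilon)\cdot\|X\|^{O(1)}$, where $f(\varepsilon)=2^{2^{2^{\mathrm{poly}(1/\varepsilon)}}}$.

We use two published results.

> **Proposition 2** (Gergov [7]). An allocation of $X$ of height at most $3L(X)$ can be computed in polynomial time.

> **Proposition 3** (Buchsbaum et al. [3]). There is an absolute constant $c$ such that an allocation of $X$ of height at most $\big(1+c\,(h_{\max}/L(X))^{1/7}\big)L(X)$ can be computed in polynomial time, where $h_{\max}$ is the largest height in $X$.

We take $c$ to be a positive integer and put $\kappa(\alpha)=(\alpha/c)^7$. For $\alpha\le1$ we have $\kappa(\alpha)\le\alpha$. The bound in Proposition 3 equals $L+c\,h_{\max}^{1/7}L^{6/7}$, which increases in both $L$ and $h_{\max}$. This gives the form we need.

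> **Corollary 4.** If $L(X)\le\lambda$ and all heights in $X$ are at most $\kappa(\alpha)\lambda$, then an allocation of $X$ of height at most $(1+\alpha)\lambda$ can be computed in polynomial time.

**Cells and containers.** We will often subdivide time by a finite set of points.

> **Definition 5** (Cells, fine sets, sparse sets). Let $P\subseteq\mathbb R$ be finite. The *$P$-cells* are the components of $\mathbb R\setminus P$. An item *spans* a cell $C$ if its lifetime contains $C$. It *has an end in* $C$ if an endpoint of its lifetime lies in $C$.
>
> - $P$ is *$\zeta$-fine* for $X$ if, for every $P$-cell $C$, the items of $X$ with an end in $C$ have total height at most $\zeta$.
> - $P$ is *$(\delta,W)$-sparse* for $X$ if every item of $X$ of height less than $\delta$ is alive at no more than $W$ points of $P$.

An item whose lifetime meets a cell either spans it or has an end in it. Supersets of $\zeta$-fine sets are $\zeta$-fine.

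> **Proposition 6.** One can compute in polynomial time a $\zeta$-fine set for $X$ that consists of at most $2h(X)/\zeta$ endpoints of lifetimes.

*Proof.* Weight each point by the total height of the items that have it as an endpoint. The weights sum to $2h(X)$. Scan the points from left to right and add up their weights. Whenever the sum exceeds $\zeta$, select the current point and reset the sum to zero. ∎

> **Definition 7** (Containers and cores). A *container* is an open axis-parallel rectangle. In an allocation $y$, the *$\alpha$-core* of an item $x$ is
> $$I(x)\times\big(y(x)+\alpha h(x),\ y(x)+(1-\alpha)h(x)\big).$$

If the vertical axis is stretched by $1/(1-2\alpha)$, the $\alpha$-core of $x$ becomes exactly large enough to hold $x$.

## 3 Algorithm for large items

This section treats instances in which all heights are bounded from below. We will eventually reduce the general problem to this case. The argument is standard (compare [3]), and we include it to make the running time explicit.

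> **Lemma 8.** Let $\sigma,\delta\le1/2$ be unit fractions. If $\mathrm{OPT}(X)\le1$ and all heights in $X$ are at least $\delta$, then an allocation of height at most $(1+\sigma)\mathrm{OPT}(X)$ can be computed in time $(1/(\sigma\delta))^{O(1/\delta)}\cdot\|X\|^{O(1)}$.

We first restrict the addresses to a grid.

> **Proposition 9.** Under these assumptions, some allocation of height at most $(1+\sigma)\mathrm{OPT}(X)$ uses only multiples of $\sigma\delta$ as addresses.

*Proof.* Let $y$ be optimal, and let $y'(x)$ be $(1+\sigma)y(x)$ rounded up to a multiple of $\sigma\delta$. Since $\sigma\delta\le\sigma h(x)$, we have $y'(x)+h(x)\le(1+\sigma)(y(x)+h(x))$. So every item lies inside the image of its old rectangle under vertical stretching by $1+\sigma$. These images are pairwise disjoint. ∎

*Proof of Lemma 8.* Consider the cells defined by all endpoints of lifetimes. At most $1/\delta$ items are alive in each cell. A *state* of a cell assigns to these items multiples of $\sigma\delta$ in $[0,2]$ so that their vertical ranges are disjoint. Each cell has $(1/(\sigma\delta))^{O(1/\delta)}$ states.

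Every item is alive in a run of consecutive cells, and two items with intersecting lifetimes share a cell. Hence allocations with these addresses correspond to sequences of states in which consecutive states agree on their common items. Dynamic programming from left to right finds such a sequence of least height, and Proposition 9 bounds that height. ∎

## 4 Giving structure to the allocation

We now show that, near a bounded number of given moments, the very small items of an allocation can be enclosed in containers at the cost of removing a set of small load. The statement is purely existential, and the algorithm will never search for these containers.

Throughout this section, fix unit fractions $\alpha\le1/4$ and $\delta$, and a positive integer $W$. Put
$$\kappa=\kappa(\alpha),\qquad k=\frac{W+1}{\alpha},\qquad m=2k+2W+1,\qquad \eta=\frac{\alpha}{2m},\qquad \zeta=\frac{\alpha^2\eta}{3k},$$
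$$M=(m+2k)\Big(1+\frac2\zeta\Big)^{k+1}+1,\qquad g_i=\frac{\delta\alpha^2}{2M}\Big(\frac{\alpha\kappa}{6}\Big)^i\quad\text{for } i\in[4M/\alpha].$$
Let $g_*=g_*(\alpha,\delta,W)$ be the smallest of the $g_i$. All $g_i$ are unit fractions, and
$$\log(1/g_*)\le\log(1/\delta)+2^{\mathrm{poly}(W/\alpha)}.\tag{1}$$

> **Lemma 10** (structural lemma). Let $y$ be an allocation of $X$ of height at most $1$. Suppose that the points
> $$u_k<\dots<u_1<t_1<\dots<t_m<v_1<\dots<v_k$$
> form a $(\delta,W)$-sparse set for $X$. Then there are a number $g\in[g_*,\alpha]$, a set $S\subseteq X$, and finitely many pairwise disjoint containers of height $g$ inside $(u_k,v_k)\times(0,1)$, such that:
>
> - **(S1)** $L(S)\le7\alpha$. Every item of $S$ has height less than $\delta$, and its lifetime meets $[u_k,v_k]$.
> - **(S2)** Every item outside $S$ either has height at most $\kappa g$ and lies in a container, or has its $\alpha$-core disjoint from all containers.
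> - **(S3)** Every item outside $S$ that has height at most $\kappa g$ and is alive at some $t_i$ lies in a container.

The proof has three parts. We first define the layers and choose $g$, then find the separator, and finally deal with medium items and build the containers. Fix $X$, $y$ and the points for the rest of the section.

### 4.1 Layers and scale

Let $P_0$ consist of the $m+2k$ given points. For $s=0,1,\dots,k$, let $A_s$ be the set of items alive at some point of $P_s$. Obtain $P_{s+1}$ from $P_s$ by adding the $\zeta$-fine set for $A_s$ given by Proposition 6.

Since $L(X)\le1$, we have $h(A_s)\le|P_s|$, and so $|P_{s+1}|\le(1+2/\zeta)|P_s|$. Thus each of $P_0,\dots,P_{k+1}$ has fewer than $M$ points and at most $M$ cells. The sets $A_s$ increase with $s$, so the *layers* $A_s\setminus A_{s-1}$ are pairwise disjoint.

Given $g>0$, call an item $x$ *small* if $h(x)\le\kappa g$, *big* if $h(x)\ge g/\alpha$, and *medium* otherwise. We cannot make the load of all medium items small. We will only control those that belong to $A_k$ or lie close to an item spanning a $P_k$-cell. For a $P_k$-cell $C$, put
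$$Y_C=\{y(x): x\text{ spans }C\},\qquad R_C(g)=\{z\in[0,1]:\ \kappa g/3<\operatorname{dist}(z,Y_C)\le 2g/\alpha\}.$$
If $Y_C$ is empty, then so is $R_C(g)$. We write $|R_C(g)|$ for the total length of this set.

> **Proposition 11.** For some $g\in\{g_1,\dots,g_{4M/\alpha}\}$,
> $$h(\{x\in A_k: x\text{ is medium}\})+3\sum_{C}|R_C(g)|\le\alpha,$$
> where the sum ranges over the $P_k$-cells.

*Proof.* We have $2g_{i+1}/\alpha=\kappa g_i/3$, so the intervals $(\kappa g_i/3,\,2g_i/\alpha]$ are pairwise disjoint. Hence an item is medium for at most one $g_i$, and for each $C$ the sets $R_C(g_i)$ are pairwise disjoint. Summed over all $4M/\alpha$ values of $i$, the left-hand side is therefore at most $h(A_k)+3M\le4M$. ∎

Fix this $g$. Since $g/\alpha<\delta$, all small and medium items have height less than $\delta$.

### 4.2 Finding a separator

The *bands* are the $1/g$ intervals $(jg,(j+1)g)$ for $0\le j<1/g$. A *resident* of a band $B$ is a small item whose vertical range is contained in $B$. For each band we define $k$ candidate separators.

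> **Definition 12** (Zones and cuts). Let $B$ be a band and $s\in[k]$. A $P_s$-cell $C$ is
>
> - *spanned* for $(B,s)$ if some resident of $B$ spans $C$;
> - *busy* for $(B,s)$ if the residents of $B$ that belong to $A_{s-1}$ and have an end in $C$ have total height more than $\eta g$.
>
> Remove from $[u_s,v_s]$ all $P_s$-cells that are neither spanned nor busy. The *zone* $Z_s(B)$ is the union of those components of the remainder that contain some $t_i$. It consists of at most $m$ closed intervals, possibly single points, with endpoints in $P_s$.
>
> The *cut* $\Gamma_s(B)$ is the set of residents of $B$ that are alive at an endpoint of one of these intervals. Its *main part* $\Gamma'_s(B)$ consists of those of its items that belong to $A_s\setminus A_{s-1}$ or are alive at $u_s$ or $v_s$.

The $k$ cuts of a band overlap very little, in the following sense.

> **Proposition 13.** For every band $B$:
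>
> 1. each item belongs to $\Gamma'_s(B)$ for at most $W+1$ values of $s$;
> 2. $h(\Gamma_s(B)\setminus\Gamma'_s(B))\le\alpha g$ for every $s\in[k]$.

*Proof.* A resident belongs to at most one layer. By sparsity, it is alive at no more than $W$ of the points $u_s,v_s$. This proves the first claim.

Let $x\in\Gamma_s(B)\setminus\Gamma'_s(B)$. Then $x$ is alive at an endpoint $e\notin\{u_s,v_s\}$ of an interval of $Z_s(B)$. Since $e\in P_s$, we have $x\in A_s$, and therefore $x\in A_{s-1}$.

The interval stops at $e$, so $e$ borders a $P_s$-cell $C_e$ that is neither spanned nor busy. The lifetime of $x$ is open, so it meets $C_e$. As $C_e$ is not spanned, $x$ has an end in $C_e$. As $C_e$ is not busy, all such items $x$ have total height at most $\eta g$. There are at most $2m$ endpoints $e$, and $2m\eta g=\alpha g$. ∎

Using the same $s$ in all bands could remove a large load at a single moment. Independent choices avoid this.

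> **Proposition 14.** One can choose $s(B)\in[k]$ for every band $B$ so that $\Gamma=\bigcup_B\Gamma_{s(B)}(B)$ has load at most $4\alpha$.

*Proof.* Choose the values $s(B)$ independently and uniformly at random, and let $\Gamma'=\bigcup_B\Gamma'_{s(B)}(B)$.

For a fixed $t$, the quantity $L_t(\Gamma')$ is a sum of $1/g$ independent random variables with values in $[0,g]$, one for each band. Its variance is thus at most $g$. By Proposition 13(1), its mean is at most $\frac{W+1}{k}L_t(X)\le\alpha$. Chebyshev's inequality gives
$$\Pr[L_t(\Gamma')>2\alpha]\le g/\alpha^2\le1/(2M).$$
Pick one test point in each $P_{k+1}$-cell. There are at most $M$ of them, so some outcome has $L_t(\Gamma')\le2\alpha$ at all test points. Fix this outcome.

We have $\Gamma'\subseteq A_k$, and $P_{k+1}$ is $\zeta$-fine for $A_k$. Hence $L_t(\Gamma')\le2\alpha+\zeta\le3\alpha$ throughout every $P_{k+1}$-cell. The same bound holds at the points of $P_{k+1}$, because an item alive at a point is also alive just after it. Finally, Proposition 13(2), summed over the bands, gives $h(\Gamma\setminus\Gamma')\le\alpha$. ∎

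Fix these choices and write $Z(B)=Z_{s(B)}(B)$.

### 4.3 Proof of the Structural Lemma

The containers will be cut out of the sets $Z(B)\times B$. Let $S_{\rm med}$ be the set of medium items that meet at least one of these sets.

> **Proposition 15.** $L(S_{\rm med})\le2\alpha$.

*Proof.* Fix a time $t$. If $t\in P_k$, then every item alive at $t$ belongs to $A_k$, and Proposition 11 gives the bound. Otherwise let $C_s$ be the $P_s$-cell containing $t$, and put $C=C_k$. Then $C\subseteq C_s$ for all $s\in[k]$.

Consider an item $x\in S_{\rm med}\setminus A_k$ alive at $t$. Its lifetime is contained in $C$. Choose a band $B$ such that $x$ meets $Z(B)\times B$, and let $s=s(B)$. Then $C_s$ meets $Z_s(B)$, so it is spanned or busy for $(B,s)$. We bound the two cases separately.

*Spanned cells.* Here some resident of $B$ spans $C$, so the closure of $B$ contains a point of $Y_C$. Every point of the vertical range of $x$ is therefore within distance $h(x)+g\le2g/\alpha$ of $Y_C$.

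On the other hand, every item spanning $C$ is alive at $t$. So the open vertical range of $x$ contains no point of $Y_C$. Its middle third is thus at distance at least $h(x)/3>\kappa g/3$ from $Y_C$, and hence lies in $R_C(g)$. Items alive at $t$ have disjoint vertical ranges, so the items in this case have total height at most $3|R_C(g)|$.

*Busy cells.* For each $s$, the set $P_s$ is $\zeta$-fine for $A_{s-1}$. So $C_s$ is busy for $(B,s)$ for at most $\zeta/(\eta g)$ bands $B$. The medium items alive at $t$ whose vertical ranges meet a given band have total height at most $g+2g/\alpha\le3g/\alpha$. Summing over $s$, the items in this case have total height at most
$$k\cdot\frac{\zeta}{\eta g}\cdot\frac{3g}{\alpha}=\alpha.$$

By Proposition 11, the items of the first case and the medium items of $A_k$ together have total height at most $\alpha$. ∎

*Proof of Lemma 10.* Let $S_{\rm line}$ consist of the small items that are not residents of any band and whose lifetimes meet $[u_k,v_k]$. The vertical range of such an item contains one of the fewer than $1/g$ boundaries between bands. At any time, each boundary lies in at most one item. Hence $L(S_{\rm line})\le\kappa\le\alpha$.

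Put $S=\Gamma\cup S_{\rm med}\cup S_{\rm line}$. Propositions 14 and 15 give $L(S)\le7\alpha$. All items of $S$ are small or medium, and their lifetimes meet $[u_k,v_k]$. This proves (S1).

For each band $B$, take the interior of $Z(B)$ and remove the closures of the lifetimes of all big items whose vertical ranges contain $B$. For every component $J$ of the remaining open set, declare $J\times B$ a container. We check (S2) and (S3) for an item $x\notin S$.

- *$x$ is big.* Then $\alpha h(x)\ge g$. If the vertical range of its $\alpha$-core meets a band $B$, then the vertical range of $x$ contains $B$. In that case $I(x)$ was removed when the containers in $B$ were formed. So the core avoids all containers.
- *$x$ is medium.* It avoids all containers because $x\notin S_{\rm med}$.
- *$x$ is small and not a resident.* Its lifetime misses $[u_k,v_k]$. So it avoids all containers and is alive at no $t_i$.
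- *$x$ is a resident of $B$.* Since $x\notin\Gamma$, its lifetime is either disjoint from $Z(B)$ or contained in the interior of $Z(B)$. In the first case, $x$ avoids all containers and is alive at no $t_i$. In the second case, the open interval $I(x)$ is disjoint from the lifetimes of the big items covering $B$, and hence from their closures. So $x$ lies in a container. ∎

## 5 The algorithm

We now prove Theorem 1. The first subsection shows that very small items can be replaced by boxes at almost no cost, provided all items below a given height are short-lived. The second removes this assumption.

### 5.1 Boxing short-lived items

Fix unit fractions $\alpha\le1/4$ and $\delta$, and a positive integer $W$. We will apply Lemma 10 with parameters $(\alpha,\delta,2W)$. Let $\kappa,k,m,g_*$ be the corresponding constants, so that $m=2k+4W+1$. Define the unit fractions
$$\theta=\frac{\alpha g_*}{10W},\qquad \beta=\frac{\kappa g_*\theta^3}{16},\qquad \mu=\mu(\alpha,\delta,W)=\frac{\theta\beta}{2}.\tag{2}$$
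Note that $\mu<\beta\le\kappa g_*<\delta$.

> **Definition 16** (Boxing). Let $Q$ be a nonempty set of items of height at most $\mu$, all alive at a common time, with $h(Q)\le1$. Take the $\theta$-fine set for $Q$ from Proposition 6, and add the leftmost and the rightmost endpoint of the lifetimes in $Q$. The *type* $\hat I(x)$ of $x\in Q$ is the smallest open interval that contains $I(x)$ and has both endpoints in this set. Let $Q^J$ be the set of items of type $J$.
>
> Split each $Q^J$ into *batches* of total height at most $\beta$, opening a new batch only when the next item does not fit in the current one. Replace each batch by a *box*, which is a new item of height $\beta$ and lifetime $J$. The set of boxes is $\mathrm{box}(Q)$. We put $\mathrm{box}(\emptyset)=\emptyset$.

The items of a batch can be stacked inside their box. All types are contained in the interval $I(Q)=\bigcup_{x\in Q}I(x)$.

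> **Proposition 17.** In this setting:
>
> 1. there are at most $8/\theta^2$ types;
> 2. the boxes of type $J$ have total height between $h(Q^J)$ and $(1+\theta)h(Q^J)+\beta$;
> 3. for every $t$, the items $x\in Q$ with $t\in\hat I(x)\setminus I(x)$ have total height at most $\theta$.

*Proof.* The endpoints of types come from a set of at most $2/\theta+2\le4/\theta$ points, which gives the first claim. Every batch of a type, except the last, has total height more than $\beta-\mu\ge\beta/(1+\theta)$, which gives the second.

If $t\in\hat I(x)\setminus I(x)$, then no selected point lies in the closed interval between $t$ and the nearest endpoint of $I(x)$. So $t$ lies in a cell in which $x$ has an end, and the third claim follows from fineness. ∎

Boxing does not look at any allocation. Nevertheless, it almost preserves the optimum.

> **Lemma 18.** Suppose $\mathrm{OPT}(X)\le1-60\alpha$ and $T$ is $(\delta,W)$-sparse for $X$. Let $(Q_\tau)_{\tau\in T}$ be pairwise disjoint subsets of $X$, where every item of $Q_\tau$ is alive at $\tau$ and has height at most $\mu$. Obtain $X^*$ from $X$ by replacing every $Q_\tau$ with $\mathrm{box}(Q_\tau)$. Then $\mathrm{OPT}(X^*)\le\mathrm{OPT}(X)+60\alpha$.

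*Proof.* Call the sets $Q_\tau$ *groups*. If $t\in I(Q_\tau)$, then a single item of height less than $\delta$ is alive at both $t$ and $\tau$. Sparsity therefore gives the following.

$(*)$ Each $I(Q_\tau)$ contains at most $2W$ points of $T$, and each time lies in at most $2W$ of the intervals $I(Q_\tau)$.

Extend $T$ to an increasing sequence $(\tau_j)_{j\in\mathbb Z}$ by adding points far to the left and right, with empty groups. Divide this sequence into *blocks* of $m$ consecutive points.

We first box the groups of the odd blocks, and then those of the even blocks. By $(*)$, the set $T$ is $(\delta,2W)$-sparse for the instance before each of these two stages. It suffices to show that one stage, applied to such an instance with optimum $H\le1$, gives optimum at most $H+30\alpha$. Fix an allocation of height $H$. Call the blocks and groups treated in this stage *active*.

*Containers.* Consider an active block $\tau_{j+1},\dots,\tau_{j+m}$ with at least one nonempty group. Apply Lemma 10, using the block as $t_1,\dots,t_m$ and the $k$ neighbouring points on either side as the $u_s$ and $v_s$. By (S1) and sparsity, the removed items and the containers all lie within the time interval
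$$(\tau_{j-k-2W},\ \tau_{j+m+k+2W+1}).$$
Since $m=2k+4W+1$, these intervals are disjoint for different active blocks. So the union $S$ of the removed sets has load at most $7\alpha$, and all the containers are pairwise disjoint.

Discard the containers in which no item lies. The remaining ones lie below height $\min(1,H+\alpha)$. By (S2), each item outside $S$ is of one of two kinds:

- *contained*: it lies in a container of some height $g$ and has height at most $\kappa g$;
- *rigid*: its $\alpha$-core avoids all containers.

By (S3), every item of an active group is contained or belongs to $S$.

*Distributing the boxes.* Fix an active group $Q=Q_\tau$. Its contained items lie in at most $1/g_*$ containers, because all these containers are present at time $\tau$. Call a contained item $x\in Q$ *fitting* if $\hat I(x)$ lies within the time interval of its container. If $x$ is contained but not fitting, then an endpoint of that time interval belongs to $\hat I(x)\setminus I(x)$. By Proposition 17(3), such items have total height at most $2\theta/g_*$.

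Let $f_{J,K}$ be the total height of the fitting items of type $J$ in a container $K$. Give $\lfloor f_{J,K}/\beta\rfloor$ boxes of type $J$ to each $K$, stopping if the boxes run out. By Proposition 17(2), the *leftover* boxes of type $J$ have total height at most
$$\Big(h(Q^J)-\sum_K f_{J,K}\Big)+\theta h(Q^J)+\frac{2\beta}{g_*}.$$
The bracket counts the items of type $J$ that belong to $S$, or are contained but not fitting. Sum over the types containing a time $t$, and use Proposition 17(1) and (3). The leftover boxes of $Q$ alive at $t$ then have total height at most
$$\big(L_t(S\cap Q)+\theta\big)+\frac{2\theta}{g_*}+\theta+\frac{16\beta}{\theta^2g_*}\ \le\ L_t(S\cap Q)+\frac{5\theta}{g_*}.$$
No such boxes exist unless $t\in I(Q)$.

Let $S'$ consist of all leftover boxes and all items of $S$ outside the active groups. By $(*)$,
$$L(S')\le L(S)+2W\cdot5\theta/g_*\le8\alpha.$$

*The new allocation.* Stretch the vertical axis by $1/(1-2\alpha)\le1+4\alpha$, and place each rigid item in its stretched core.

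Consider a container $K$ of original height $g$. It must hold the boxes given to it and its contained items outside the active groups. Their lifetimes lie within the time interval of $K$, and their heights are at most $\kappa g$.

At a time $t$, the boxes given to $K$ by a group $Q$ have total height at most that of the items $x\in Q$ contained in $K$ with $t\in\hat I(x)$. By Proposition 17(3) and $(*)$, the load to be placed in $K$ is therefore at most $g+2W\theta\le(1+\alpha)g$. Corollary 4 places it within height $(1+\alpha)^2g\le g/(1-2\alpha)$, that is, inside the stretched container.

Everything placed so far lies below height $H+5\alpha$. By Proposition 2, the set $S'$ fits on top in additional height $24\alpha$. The total is at most $H+30\alpha$. ∎

### 5.2 Full algorithm

To apply Lemma 18 we need a sparse set of times. The next lemma provides one after a small load of long-lived items is set aside. It also ensures that the items missed by these times have smaller load than before.

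> **Lemma 19.** Let $N$ be a set of items with $L(N)\le\lambda$, and let $0<\sigma\le\lambda$. One can compute in polynomial time a set $V$ of at most $3|N|$ times and a partition $N=N_{\rm long}\cup N_{\rm short}\cup N_{\rm rest}$ such that:
>
> 1. $L(N_{\rm long})\le4\sigma$, and $V$ is $\sigma^2$-fine for $N_{\rm long}$;
> 2. every item of $N_{\rm short}$ is alive at between $1$ and $2+48/\sigma$ points of $V$;
> 3. no item of $N_{\rm rest}$ is alive at a point of $V$, and $L(N_{\rm rest})\le\lambda-\sigma$.

*Proof.* Say that an item *avoids* a set of times if it is alive at none of them. Start with the midpoints of all lifetimes. Delete points one at a time to obtain an inclusion-wise minimal set $U$ such that the items avoiding $U$ have load at most $\lambda-\sigma$. Let $N_{\rm long}$ consist of the items alive at three or more points of $U$.

Let $u^-<u<u^+$ be consecutive points of $U$. By minimality, there is a time $t$ such that the set $Y$ of items alive at $t$ and avoiding $U\setminus\{u\}$ has $h(Y)>\lambda-\sigma$. Some item of $Y$ must be alive at $u$, so $u^-<t<u^+$. The items alive at both $u^-$ and $u^+$ are then alive at $t$ and lie outside $Y$. Their total height is thus less than $\sigma$.

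Now fix any time $t$. Consider the last three points of $U$ that are at most $t$ and the first three that exceed $t$, as far as they exist. Every long item alive at $t$ is alive at three consecutive points among these. There are at most four such triples, so $L(N_{\rm long})\le4\sigma$.

A long item that meets a $U$-cell $C$ is alive at an endpoint of $C$. Such items therefore have total height at most $8\sigma$. Proposition 6 gives a $\sigma^2$-fine set for them with at most $16/\sigma$ points, of which we keep those in $C$. Let $V$ consist of $U$ and the points kept in all cells. Then $V$ is $\sigma^2$-fine for $N_{\rm long}$, and it contains only midpoints and endpoints of lifetimes.

An item outside $N_{\rm long}$ meets at most three $U$-cells, so it is alive at no more than $2+48/\sigma$ points of $V$. Put it in $N_{\rm rest}$ if it avoids $V$, and in $N_{\rm short}$ otherwise. Items of $N_{\rm rest}$ avoid $U$, which bounds their load. ∎

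Let $X_0$ be the input, with $n\ge1$ items. Scale the heights so that $L(X_0)=1/4$. By Proposition 2, we have $1/4\le\mathrm{OPT}(X_0)\le3/4$. Put
$$D=\lceil100/\varepsilon\rceil,\qquad \sigma=1/D,\qquad \alpha=\sigma^2/60,\qquad W=5+96/\sigma,$$
$$\delta_0=\sigma,\qquad \delta_{i+1}=\mu\big(\alpha,\ \kappa(\sigma)\delta_i,\ W\big).$$

The algorithm maintains an instance $X$ whose items are *pending* or *settled*. The pending items are input items and form a set $N$. Settled items are never changed again.

Some settled items are artificial items called *bins*, which represent reserved memory. Each bin $b$ *stores* a set $X_b$ of input items. Every input item is in exactly one place: it belongs to $X$, it belongs to the batch of a settled box that is not a bin, or it is stored in a bin.

The *reserve* of a time interval $E$ is
$$\mathrm{res}(E)=\sum_{\text{bins } b\,:\ E\subseteq I(b)}\Big(h(b)-\max_{t\in E}L_t(X_b)\Big).$$
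After $i$ rounds, the following invariants will hold.

- **(I1)** All settled items have height at least $\delta_i$, and $\mathrm{OPT}(X)\le\mathrm{OPT}(X_0)+6\sigma+i\sigma^2$.
- **(I2)** $L(N)\le1-i\sigma$.
- **(I3)** For every bin $b$ we have $L(X_b)\le h(b)$. Every $x\in X_b$ satisfies $I(x)\subseteq I(b)$ and $h(x)\le\kappa(\sigma)h(b)$.
- **(I4)** Every component $E$ of $\bigcup_{x\in N}I(x)$ has $\mathrm{res}(E)\ge6\sigma-i\sigma^2$.

Initially all input items are pending, and there is one empty bin of height $6\sigma$ whose lifetime contains all others. The invariants then hold for $i=0$. For $i\le D$, invariant (I1) implies $\mathrm{OPT}(X)\le3/4+7\sigma\le1-60\alpha$, and (I4) gives a reserve of at least $5\sigma$.

> **Lemma 20.** Let $0\le i<D$. From a state satisfying the invariants for $i$, one can compute a state satisfying them for $i+1$. This adds at most $3n^2$ items to $X$ and takes time polynomial in the size of the state and in $\log(1/\delta_{i+1})$.

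*Proof.* Put $\delta=\kappa(\sigma)\delta_i$ and $\mu=\delta_{i+1}$. An *old component* is a component of the union of the pending lifetimes at the start of the round. The round has four steps.

*Step 1: splitting.* Settle all pending items of height at least $\delta$. Apply Lemma 19 to the remaining pending items, with $\lambda=1-i\sigma\ge\sigma$.

*Step 2: storing the long items.* Treat each old component $E$ separately. For every bin $b$ with $E\subseteq I(b)$, let $c_b$ be its term in $\mathrm{res}(E)$ at the start of the round. There are at most $1/\delta_i$ such bins, and $\sum_b c_b\ge5\sigma$.

Process the long items inside $E$ in order of their left endpoints. When we reach $x$, the earlier long items whose lifetimes meet $I(x)$ are all alive just after the left endpoint of $x$. Their total height is thus at most $4\sigma$. Let $d_b$ be the total height of those among them that were stored in $b$. Then $\sum_b(c_b-d_b)\ge\sigma$, so some bin satisfies
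$$c_b-d_b\ge\sigma\delta_i\ge\delta>h(x).$$
Store $x$ in this bin. The load added to $b$ within $E$ never exceeds $c_b$, and $h(x)<\delta\le\kappa(\sigma)h(b)$. Hence (I3) is preserved.

*Step 3: recovering their space.* Remove the long items from $X$. For every long item $x$ and every $V$-cell $C$ that it spans, add an artificial item with height $h(x)$ and lifetime $C$, called a *piece*. The pieces of $x$ fit inside the rectangle of $x$, so $\mathrm{OPT}(X)$ does not increase. There are at most $3n^2$ pieces.

*Step 4: boxing.* Let $T$ consist of $V$ and the midpoints of the bounded $V$-cells. Every item of $X$ of height less than $\delta$ is now a piece or belongs to $N_{\rm short}\cup N_{\rm rest}$. It is therefore alive at no more than $2(2+48/\sigma)+1=W$ points of $T$. So $T$ is $(\delta,W)$-sparse.

Define the groups as follows.

- For $\tau\in V$, let $Q_\tau$ consist of the short items of height at most $\mu$ for which $\tau$ is the first point of $V$ in their lifetime.
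- For the midpoint $\tau$ of a cell $C$, let $Q_\tau$ consist of the pieces of height at most $\mu$ with lifetime $C$.

Replace every group by its boxes. Settle all these boxes, all remaining short items and all remaining pieces. The remaining pieces and the boxes made from pieces become new empty bins, and the pieces in those boxes are forgotten. The new pending set is $N_{\rm rest}$.

It remains to check the invariants. All settled items have height at least $\mu$. By Lemma 18, the optimum grew by at most $60\alpha=\sigma^2$. This gives (I1). Lemma 19 gives (I2). Invariant (I3) was checked in Step 2 and is trivial for the new bins.

For (I4), let $E'$ be a new component. It lies in an old component $E$ and in a $V$-cell $C$. Let $\rho$ be the total height of the long items spanning $C$. By fineness, the long items meeting $C$ have total height at most $\rho+\sigma^2$. So the old bins contribute at least $(6\sigma-i\sigma^2)-\rho-\sigma^2$ to the new reserve of $E'$.

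The pieces with lifetime $C$ had total height $\rho$. Boxing them does not change their lifetime and does not decrease their total height. Hence the new empty bins contribute at least $\rho$. Altogether, $\mathrm{res}(E')\ge6\sigma-(i+1)\sigma^2$. ∎

*Proof of Theorem 1.* Apply Lemma 20 for $i=0,\dots,D-1$. By (I2), no pending items remain. By (I1), all items of the final instance $X$ have height at least $\delta_D$, and $\mathrm{OPT}(X)\le\mathrm{OPT}(X_0)+7\sigma$.

Compute an allocation of $X$ by Lemma 8 and stretch it vertically by $1+\sigma$. Leave each input item of $X$ in its stretched rectangle, and stack each batch of input items inside its box. By (I3) and Corollary 4, the items stored in a bin can be placed inside its stretched rectangle in polynomial time.

This is an allocation of $X_0$. Since $\mathrm{OPT}(X_0)\ge1/4$ and $\sigma\le\varepsilon/100$, its height is at most
$$(1+\sigma)^2\big(\mathrm{OPT}(X_0)+7\sigma\big)\le(1+\sigma)^2(1+28\sigma)\,\mathrm{OPT}(X_0)\le(1+\varepsilon)\,\mathrm{OPT}(X_0).$$

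The final instance has $O(Dn^2)$ items. Both $W$ and $1/\alpha$ are polynomial in $1/\varepsilon$, so (1) and (2) give
$$\log(1/\delta_{i+1})\le5\log(1/\delta_i)+2^{\mathrm{poly}(1/\varepsilon)}.$$
After $D=O(1/\varepsilon)$ rounds, $\log(1/\delta_D)\le2^{\mathrm{poly}(1/\varepsilon)}$. The running time now follows from Lemmas 8 and 20. Randomness was used only in the existence proof of Proposition 14, so the algorithm is deterministic. ∎

## 6 Conclusion

DSA has an efficient approximation scheme, and no fully polynomial one unless $\mathsf P=\mathsf{NP}$. The algorithm only stores and boxes items greedily and then runs a dynamic program. The separators and containers appear in the analysis alone.

The dependence on $\varepsilon$ is far from practical. One exponential comes from the growth of the sets $P_s$, a second from the search for a scale in Proposition 11, and a third from the dynamic program. We leave open whether the running time can be reduced to $2^{\mathrm{poly}(1/\varepsilon)}\cdot\|X\|^{O(1)}$. Our analysis compares the output with $\mathrm{OPT}$ directly, so it also does not determine the worst-case ratio between $\mathrm{OPT}$ and the load.
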